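# The ω-categoricity problem for second-order differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic solution of a geometrically trivial minimal differential equation of order two is algebraically related to only finitely many other generic solutions. Every such equation is therefore a finite cover of one whose distinct generic solutions are all independent, and every autonomous strongly minimal equation of order two is ω-categorical. We also give an explicit non-autonomous equation of order two that is strongly minimal and geometrically trivial but has infinitely many algebraic solutions. Thus ω-categoricity can fail in order two, and algebraic solutions are the only obstruction.

## 1. Introduction

We work in $\mathrm{DCF}_0$ and use [P] for stability theory. The *order* of a tuple $u$ over a differential field $k$ is $\operatorname{trdeg}_k k\langle u\rangle$. A stationary type is *minimal* if it has Lascar rank one. A minimal type is *geometrically trivial* if pairwise independent realisations are independent. It is *completely disintegrated* if distinct realisations are independent.

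Freitag, Jaoui and Moosa [FJM] proved that a type of order greater than one is completely disintegrated as soon as any three distinct realisations are independent. This leaves the question of what the relations are when there are some. By the Hrushovski–Sokolović trichotomy, nontrivial minimal types come from the constants or from Manin kernels. The trivial ones have no known classification.

The main conjecture about them, usually attributed to Lascar, was that a trivial strongly minimal set $\mathcal Y$ is *ω-categorical*. This means that $\mathcal Y\cap k^{\rm alg}$ is finite for every finitely generated differential field $k$ over which $\mathcal Y$ is defined. It combines two assertions:

* **(R)** A generic solution is interalgebraic with only finitely many others.
* **(S)** Only finitely many solutions are algebraic over the field of definition.

The best previous results are as follows; see [FLLN] for a recent account.

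* In order one, both hold (Hrushovski [H], Freitag–Moosa [FM]).
* In order three, (R) fails for the $j$-function (Freitag–Scanlon [FS]). Further counterexamples, of order at least three, come from arithmetic Fuchsian groups [CFN] and Shimura varieties [PS].
* In order two, both were known for particular families, such as the generic Painlevé equations [NP]. To my knowledge the general case was open, even for autonomous equations.

We settle order two: (R) always holds, and (S) can fail.

**Theorem A.** *Let $p$ be a geometrically trivial minimal type of order two over a differential field $k$, and let $u\models p$. Only finitely many realisations of $p$ are algebraic over $k\langle u\rangle$. Consequently there is a finite-to-one differential rational map $\pi$ over $k$ such that realisations $u_1,\dots,u_m$ of $p$ are independent if and only if $\pi(u_1),\dots,\pi(u_m)$ are distinct.*

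The $j$-function shows that "two" cannot be replaced by "three". Manin kernels of elliptic curves show that triviality is needed.

**Corollary B.** *A geometrically trivial strongly minimal set of order two, defined over a finitely generated $k$, is ω-categorical if and only if it has finitely many points in $k^{\rm alg}$. Every strongly minimal set of order two defined over the constants is ω-categorical.*

**Theorem C.** *The equation*

$$
\begin{aligned}
3y''={}&\frac{t(t-1)}{y(y-1)(y-t)}\,y'^3+\Big(\frac2y+\frac2{y-1}-\frac1{y-t}\Big)y'^2\\
&-\Big(\frac2t+\frac2{t-1}+\frac1{y-t}\Big)y'+\frac{y(y-1)}{t(t-1)(y-t)}
\end{aligned}\tag{1}
$$

*defines a strongly minimal set. Any distinct solutions outside $\mathbb C(t)^{\rm alg}$ are independent over $\mathbb C(t)$. Infinitely many solutions are algebraic over $\mathbb Q(t)$. In particular, the set is geometrically trivial and not ω-categorical.*

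**Method.** A relation between two solutions is a self-correspondence of a surface that commutes with a derivation. The central step (§4) shows that, after a finite quotient, all these correspondences are étale in codimension one over a single open surface. We then rule out each logarithmic Kodaira dimension using the poles of the derivation (§§5–7). Theorem C is proved separately in §9. Equation (1) describes the complex geodesics of a Picard modular surface.

## 2. The group of relations

We use a standard property of a trivial minimal type $q\in S(k)$.

**(T)** *If $k'\supseteq k$, then realisations of the nonforking extension $q|k'$ that are pairwise independent over $k$ are independent over $k'$.*

Indeed, a dependence over $k'$ is already witnessed over $k$ together with a Morley sequence of the tuple over $k'$. That sequence consists of realisations of $q$, so triviality applies.

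By (T), the finiteness in Theorem A is unaffected by nonforking extension or restriction. We may therefore take $k$ countable, and then pass to a saturated differentially closed field $K\supseteq k$ of cardinality $2^{\aleph_0}$. As an abstract field, $K$ is isomorphic to $\mathbb C$. We fix an isomorphism when using complex analysis; those arguments never involve the derivation of $K$.

Let $u\models p|K$ and $\Omega=K\langle u\rangle^{\rm alg}$, and write $D$ for the derivation. Put
$$G=\operatorname{Aut}_D(\Omega/K).$$
The orbit $Gu$ is the set of realisations of $p|K$ in $\Omega$. It lies in $k\langle u\rangle^{\rm alg}$ by (T). Hence all $G$-orbits in $\Omega$ are countable.

**Through §7 we assume, for a contradiction, that $Gu$ is infinite.** By minimality, $\Omega$ is algebraic over $K\langle x\rangle$ for every $x\in\Omega\setminus K$. Thus

$$\text{every }x\in\Omega\setminus K\text{ has order two and has an infinite }G\text{-orbit.}\tag{2}$$

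A *level* is a differential subfield $F\subset\Omega$ that is a finitely generated field extension of $K$ with $F^{\rm alg}=\Omega$. Finite extensions of levels are levels. We put $U_F=\operatorname{Gal}(\Omega/F)\subseteq G$.

**Lemma 2.1.**

(a) *Suppose a one-dimensional $F$-vector space carries a connection over $D$. Every finite-dimensional $K$-subspace stable under the connection has dimension at most one.*

(b) *If $w\in\mathbb P^n(\Omega)$ and $Gw\subseteq \mathrm{PGL}_{n+1}(K)w$, then $w\in\mathbb P^n(K)$. In particular, every finite-dimensional $G$-stable $K$-subspace of $\Omega$ lies in $K$.*

(c) *Let $A$ be a semiabelian variety over $K$ and let $x\in A(\Omega)$. Suppose that for each $g\in G$ we have $n\,gx=\alpha(x)+b$ for some $n\ge1$, $\alpha\in\operatorname{End}A$ and $b\in A(K)$. Then $x\in A(K)$.*

*Proof.* (a) Since $K$ is differentially closed, the subspace has a horizontal basis. Ratios of basis vectors are constants, so they lie in $K$ by (2).

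(b) We may assume that $w$ lies on no $K$-hyperplane, so that $M\mapsto Mw$ is injective. The stabiliser of $\operatorname{tp}(w/K)$ in $\mathrm{PGL}_{n+1}(K)$ is definable and is in bijection with the countable set $Gw$. By saturation it is finite. Now apply (2).

(c) We use differential characters, as in work of Manin and Buium. Let $\nabla_r:A\to\tau^rA$ be the $r$-th prolongation. Consider the homomorphisms $\mu=\chi\circ\nabla_r$, where $\chi\in\operatorname{Hom}(\tau^rA,\mathbb G_a)$. For fixed $r$ they form a finite-dimensional space stable under $\operatorname{End}A$. So $1$ and the $\mu(x)$ span a $G$-stable space, and (b) gives $\mu(x)\in K$.

The group $\tau^rA$ is a vector extension of $A$, and $\dim\operatorname{Ext}(A,\mathbb G_a)\le\dim A$. Hence the common kernel of the $\chi$ has dimension at most $2\dim A$, for every $r$. If $x_1,\dots,x_m$ are independent realisations of $\operatorname{tp}(x/K)$, their sum $s$ therefore has order at most $2\dim A$.

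Suppose $x\notin A(K)$ and take $m>\dim A$. Not all the $x_i$ are algebraic over $K\langle s\rangle$, so by symmetry none is. Their type is trivial and minimal, so (T) makes them independent over $K\langle s\rangle$. This contradicts $\sum x_i=s$. ∎

## 3. Poles of the derivation

By a *valuation* we mean an extension to $\Omega$ of a divisorial valuation of a level over $K$. Proportional valuations are identified. We write $k_\nu$ for the residue field and $\operatorname{gr}\Omega$ for the associated graded ring.

Given a transcendence basis $x,y$, let $\partial$ be the extension of $D|_K$ that kills $x$ and $y$. Then
$$D=\partial+(Dx/x)\,x\partial_x+(Dy)\,\partial_y.$$
Choose $x$ to be a uniformiser of $\nu$ in a level, and $y$ a unit with transcendental residue. Puiseux expansions in $x$ show that $\partial$, $x\partial_x$ and $\partial_y$ do not decrease $\nu$. Therefore
$$a(\nu):=\sup_{f\in\Omega^\times}\big(\nu(f)-\nu(Df)\big)=\max\{0,-\nu(Dx/x),-\nu(Dy)\}.$$
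We write $a_F(\nu)$ for this number when $\nu(F^\times)=\mathbb Z$, and also $a(E)$ when $\nu$ comes from a prime divisor $E$ on a model of $F$.

Suppose $a=a(\nu)>0$. Then $D$ induces a nonzero $K$-linear derivation $\bar D$ of $\operatorname{gr}\Omega$ of degree $-a$. An element of $G$ preserving the valuation ring preserves $a$, and hence preserves $\nu$ exactly.

Call $\nu$ *transverse* if $a>0$ and $\bar D$ kills $k_\nu$. In that case there is a canonical nonzero $\theta$ of degree $-a$, lying in $\operatorname{gr}F$ for every level $F$, such that
$$\bar Df=\frac{\nu(f)}a\,\theta f\qquad\text{for homogeneous }f.\tag{3}$$
In particular, $\nu(Df)=\nu(f)-a$ whenever $\nu(f)\ne0$.

The derivation is regular along a prime divisor $E$ in exactly two cases. Either $a(E)=0$, and $E$ is invariant; or $E$ is transverse with $a(E)=1$, and $E$ is not invariant.

Let $X$ be a smooth projective model of a level. Let $\Delta$ be a simple normal crossing divisor outside which $D$ is regular. Put
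$$Q=\sum_{E\subseteq\Delta}a(E)E.$$
If $h$ is a local equation of $Q$ at a point $z$, then $w=hD$ preserves the local ring $(\mathcal O_z,\mathfrak m)$. Call $z\in|Q|$ *elementary* if $w\mathfrak m\not\subseteq\mathfrak m$, or if $w$ induces a non-nilpotent endomorphism of $\mathfrak m/\mathfrak m^2$.

We need a version of Seidenberg's reduction of singularities for derivations that are not $K$-linear.

**Lemma 3.1.** *After finitely many blow-ups at points of the boundary, replacing $\Delta$ by its reduced total transform, every point of $|Q|$ is elementary.*

*Proof.* At a crossing $xy=0$, write $D=\partial+\alpha x\partial_x+\beta y\partial_y$. Blowing up crossings leaves $\partial$ unchanged and transforms $(\alpha,\beta)$ by $\mathrm{GL}_2(\mathbb Z)$. By the Newton polygon, finitely many such blow-ups make the fractional ideal $(1,\alpha,\beta)$ generated by a monomial at every crossing. That monomial is $h^{-1}$, up to a unit. If $h\in\mathfrak m$, then $h\alpha$ or $h\beta$ is a unit, so the crossing is elementary.

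At a smooth point of $\Delta$ on $E=\{x=0\}$ with $a=a(E)>0$, choose parameters $x,y$ and write
$$D=\partial+x^{-a}(Ax\partial_x+B\partial_y),\qquad \rho=\min\{\operatorname{ord}(A|_E),\ \operatorname{ord}(B|_E)-1\}.$$
The integer $\rho$ does not depend on the parameters. If $\rho=-1$, then $wy$ is a unit. If $\rho=0$, the linear part of $w$ is triangular with a nonzero diagonal entry. Only finitely many points have $\rho\ge1$. We treat them by lexicographic induction on $(\rho,a)$.

Blow up such a point, and resolve the new crossings as above. Each new divisor corresponds to a monomial valuation with coprime weights $\nu(x)=q$, $\nu(y)=r$. The first has $q=r=1$, and the others have $q\ge2$. The smooth boundary points on it are covered by the étale chart $x=s^q$, $y=s^r\zeta$, with $\zeta\neq0$ if $q\ge2$. In this chart,
$$D=\partial+s^{-qa}\Big(\frac Aq\,s\partial_s+\big(s^{-r}B-\frac rq\,\zeta A\big)\partial_\zeta\Big).$$

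Put $l=\min\{\nu(A),\nu(B)-r\}$, so that $l\le r\rho$. The new pole order is $a'=\max\{0,qa-l\}$. Suppose $a'>0$. The new coefficients restrict on $s=0$ to polynomials $A'(\zeta)$ and $B'(\zeta)$, not both zero, with
$$\deg A'\le l/r,\qquad \deg B'\le l/r+1.$$
If $q=1$, every new point has $\rho'\le l\le\rho$, and $\rho'=\rho$ forces $a'<a$. If $q\ge2$, each point has $q$ preimages in the chart. Hence $q\rho'\le\rho$ or $q(\rho'+1)\le\rho+1$, and in either case $\rho'<\rho$. ∎

**Lemma 3.2.** *On a model as in Lemma 3.1:*

(a) *Every valuation centred at a closed point satisfies $a(\nu)\ge\nu(Q)$.*

(b) *Only finitely many transverse valuations of $K(X)$ are centred at closed points.*

*Proof.* Normalise $\nu$ on $K(X)$, and let $z$ be its centre. By Izumi's theorem, the $\nu$-adic and $\mathfrak m$-adic topologies on $\mathcal O_z$ agree.

(a) Otherwise $z\in|Q|$ and $w$ strictly increases $\nu$. Then $w\mathfrak m\subseteq\mathfrak m$, and $w^n\mathfrak m\subseteq\mathfrak m^2$ for large $n$. So $z$ is not elementary.

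(b) Let $\nu$ be transverse. We first show that every multiple $w'$ of $D$ preserving $\mathcal O_z$ preserves $\mathfrak m$. If not, we can rescale $w'$ and choose parameters $x,y$ with $w'x=1$. The elements
$$y_n=\sum_{j=0}^n\frac{(-x)^j}{j!}\,w'^{\,j}y$$
lie in $\mathfrak m\setminus\mathfrak m^2$, so their valuations are bounded. But $w'y_n\in\mathfrak m^n$, while $\nu(w'y_n)-\nu(y_n)$ is constant by (3). This is a contradiction.

By (3), $D$ lowers the valuation of an element of $\mathfrak m$ of least valuation. So $D$ is not regular at $z$, and $z\in|Q|$. General points of a component $E$ of $Q$ are also excluded: take $w'=w$ if $B|_E\ne0$, and $w'=w/x$ otherwise. This leaves finitely many centres. We show that each supports at most one transverse valuation.

Since $w\mathfrak m\subseteq\mathfrak m$, we have $\nu(h)\ge a(\nu)$, and equality holds by (a). Thus $w$ acts on the graded piece of degree $j$ as multiplication by $\lambda j$, for some $\lambda\in k_\nu^\times$. The graded pieces of $\mathcal O_z$ are finite-dimensional over $K$, so $\lambda\in K$. For $0\ne f\in\mathfrak m$, the sequence
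$$(w-\lambda n)\cdots\big(w-\lambda(\nu(f)+1)\big)\big(w-\lambda\nu(f)\big)f$$
tends to zero $\mathfrak m$-adically.

Let $\nu'$ be another transverse valuation centred at $z$, with constant $\lambda'$. The same sequence tends to zero for $\nu'$. This forces $\lambda'\nu'(f)=\lambda i$ for some integer $i\ge\nu(f)$. By symmetry $\lambda'\nu'(f)=\lambda\nu(f)$, so $\nu'$ and $\nu$ are proportional. ∎

## 4. The relations are étale

Let $I_\nu\subseteq G$ consist of the elements that preserve the valuation ring of $\nu$ and act trivially on $k_\nu$.

**Lemma 4.1.** *If $\nu$ is transverse, then $[I_\nu:I_\nu\cap U_F]\le a_F(\nu)$.*

*Proof.* Put $a=a_F(\nu)$. Let $\hat F$ be the completion, with valuation ring $\hat{\mathcal O}$ and maximal ideal $\mathfrak n$. By (3) and successive approximation, $D:\mathfrak n\to\mathfrak n^{1-a}$ is bijective. Also $D\hat{\mathcal O}\subseteq\mathfrak n^{1-a}$. So the constants of $\hat F$ form a coefficient field $C$, and there is $\tau\in\mathfrak n$ with $D\tau=1$. We have $\nu(\tau)=a$, and hence $[\hat F:C((\tau))]=a$.

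An element $g\in I_\nu$ acts on the completion of $\Omega$. The differences $g\tau-\tau$ and $gc-c$, for $c\in C$, are constants of positive valuation. They vanish by (3). So $g|_{\hat F}$ is one of at most $a$ embeddings over $C((\tau))$. ∎

**Proposition 4.2.** *There are a level $F_0$ and a smooth quasi-projective model $X^\circ$ of $F_0$, on which $D$ is regular, such that the set $T$ of valuations extending prime divisors of $X^\circ$ is $G$-stable.*

*Proof.* Start with any level $F$ and put $U=U_F$. Let $\Sigma$ be the union of the groups $I_\nu$ over all transverse $\nu$. It is closed under powers and under conjugation by $G$.

By Lemma 3.2(b), the transverse valuations with $a_F>1$ form finitely many $U$-orbits. Each double coset $UgU$ is a finite union of cosets of $U$. So Lemma 4.1 gives
$$\Sigma\subseteq\sigma_1U\cup\dots\cup\sigma_rU,\qquad\sigma_i\in\Sigma.$$

We claim that $U$ has finite index in the group $\langle\Sigma\rangle U$. The argument is a variant of Dietzmann's lemma. Using $vs=(vsv^{-1})v$ for $v\in U$, any coset $s_1\cdots s_nU$ with $s_j\in\Sigma$ can be rewritten from left to right as $\sigma_{i_1}\cdots\sigma_{i_n}U$. Among the shortest such expressions, take the lexicographically least.

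If $i_j=i_{j+1}$, merging the two letters shortens the word. If $i_j>i_{j+1}$, write $\sigma_{i_j}\sigma_{i_{j+1}}=\sigma_{i_{j+1}}s$ with $s\in\Sigma$ and rewrite the tail; this gives a smaller word. So the indices strictly increase, and the index is at most $2^r$.

The fixed field $F_0$ of $\langle\Sigma\rangle U$ is therefore a level. For transverse $\nu$, the group $I_\nu$ is now the usual inertia group in $\operatorname{Gal}(\Omega/F_0)$. Hence $F_0$ has the same value group as $\Omega^{I_\nu}$, and $a_{F_0}(\nu)$ depends only on the $G$-orbit of $\nu$. So
$$T=\{\nu\text{ transverse}:a_{F_0}(\nu)=1\}$$
is $G$-stable.

By Lemma 3.2(b), there is a smooth projective model of $F_0$ on which all transverse valuations appear as divisors. Its prime divisors outside $T$ are poles of $D$ or invariant curves.

There are only finitely many invariant curves. Indeed, on an affine open set where $D$ is regular, $D$ defines a differential variety of order two and Lascar rank one. Lascar and Morley rank agree in order two [FM, §6], so its Morley rank is one. Distinct invariant curves give infinite definable subsets with finite intersections, so they are finite in number. Removing the poles and the invariant curves gives $X^\circ$. ∎

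Let $\tilde F$ be the fixed field of all the $I_\nu$ with $\nu\in T$. It is $G$-stable. By purity of the branch locus, it is the union of the function fields of the connected finite étale covers of $X^\circ$.

From now on, levels satisfy $F_0\subseteq F\subseteq\tilde F$. We write $X_F^\circ$ for the corresponding cover, and $(X,\Delta)$ for a simple normal crossing compactification of it. The prime divisors of $X_F^\circ$ are exactly the restrictions of $T$.

For $g\in G$ put $F'=F\cdot gF$. The normalisations in $F'$ of $X_F^\circ$ and of its transform by $g$ are both finite étale, and they have the same prime divisors. So they agree outside finite sets. Thus $g$ is represented by
$$X_F^\circ\xleftarrow{\ f_1\ }X_{F'}^\circ\overset{f_2}{\dashrightarrow}X_F^\circ,\tag{4}$$
where $f_1$ is finite étale and $f_2$ is defined and étale outside a finite set.

The log canonical ring $R_F=\bigoplus_m H^0(X,m(K_X+\Delta))$ consists of the pluricanonical forms that are regular along $T$ and have at most logarithmic poles along every divisorial valuation. It depends only on $F$ and $T$, so $G$ acts on $\bigcup_FR_F$. The logarithmic Kodaira dimension $\bar\kappa$ of $X_F^\circ$ is independent of $F$ [I, Ch. 11].

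For any normal projective model $Y$ of a level, put
$$Q_Y=\sum_{E\subset Y,\ E\notin T}a(E)E.$$
This construction commutes with $G$ and with pullback by finite morphisms.

## 5. There is no invariant fibration

A *rational affine connection* on a curve with rational coordinate $x$ is an equation $\ddot x=A\dot x^2$ with $A$ rational. A correspondence $g:x\mapsto\phi$ preserves it if
$$g(A)\phi_x^2=A\phi_x+\phi_{xx}.\tag{5}$$
If $g$ preserves a nonzero quadratic differential $b\,dx^2$, then it preserves the connection $A=-b_x/2b$.

**Lemma 5.1.** *Let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ be a lattice, and let $\bar B$ be the compactification of the orbifold $B=\Gamma\backslash\mathbb H$. Suppose a set of finite orbifold-étale self-correspondences of $B$ preserves a rational affine connection, or a nonzero divisor on $\bar B$. Then it preserves a nonconstant rational function.*

*Proof.* Lift the correspondences to elements of $\mathrm{PSL}_2(\mathbb R)$, and let $\Lambda$ be the group they generate together with $\Gamma$. The Lie algebra of the closure of $\Lambda$ is $\operatorname{Ad}\Gamma$-stable. By Borel density, $\Lambda$ is discrete or dense. If it is discrete, take a rational function on $\Lambda\backslash\mathbb H$.

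Suppose it is dense. An invariant connection is then invariant under all of $\mathrm{PSL}_2(\mathbb R)$. Translations and dilations force $A=0$ in the standard coordinate, and $z\mapsto-1/z$ violates (5).

An invariant divisor meeting $B$ gives a nonempty invariant discrete subset of $\mathbb H$, which is impossible. Finally, suppose the divisor is supported on cusps, with nonzero coefficients $d_c$. Let $q_c$ be the standard cusp parameters. Equality of the two pullbacks shows that $\Lambda$ permutes the horoballs $|q_c|^{|d_c|}<\epsilon$. For small $\epsilon$, their union is open, nonempty and not dense. This is again impossible. ∎

**Proposition 5.2.** *No algebraically closed field $K\subset\Omega_1\subset\Omega$ of transcendence degree one over $K$ is $G$-stable.*

*Proof.* Suppose $\Omega_1$ is such a field. Then $E=F\cap\Omega_1$ is the function field of a curve, since it contains the symmetric functions of every $U_F$-orbit in $\Omega_1$. The field $\tilde E=\tilde F\cap\Omega_1$ is $G$-stable and Galois over $E$.

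All but finitely many places of $E$ lie below a prime divisor of $X_F^\circ$ with ramification index one. These places are unramified in $\tilde E$. After enlarging $F$, every inertia group of $\tilde E/E$ is trivial or infinite. Let $B$ be the curve of unramified places. The places of $\tilde E$ above $B$ are exactly those with discrete value group, so $G$ preserves them. Hence $G$ acts on $B$ by finite étale correspondences.

If $B$ is $\mathbb P^1$ or $\mathbb A^1$, these are Möbius transformations, contrary to Lemma 2.1(b). If $B$ is $\mathbb G_m$ or an elliptic curve, its étale covers are isogenies up to translation, contrary to Lemma 2.1(c). So $B$ is hyperbolic. By Lemma 5.1 and (2), it suffices to find an invariant affine connection on $B$.

Take $x\in E\setminus K$, and put $y=Dx$ and $f=Dy$. By (2), $y$ is transcendental over $\Omega_1$. Write $f_j=\partial_y^jf$. For $g\in G$ and $\phi=gx\in\Omega_1$, we have
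$$gy\in\phi_xy+\Omega_1,\qquad gf\in\phi_xf+\phi_{xx}y^2+\Omega_1y+\Omega_1.$$
Differentiating gives
$$g(f_2)\phi_x^2=f_2\phi_x+2\phi_{xx},\qquad g(f_j)\phi_x^{\,j-1}=f_j\quad(j\ge3).\tag{6}$$

Suppose $f_4\ne0$. Then $f_4^2/f_3^3$ is $G$-invariant, so it lies in $K^\times$. Integrating gives $f_3=c(y-b)^{-2}$ with $c\in K^\times$ and $b\in\Omega_1$. Then the exact differential $df_1=f_2\,dy$ over $\Omega_1$ has a nonzero residue, which is impossible.

So $f_3\in\Omega_1$. If $f_3\ne0$, the quadratic differential $f_3\,dx^2$ is invariant. If $f_3=0$, then $A=f_2/2\in\Omega_1$ satisfies (5). In both cases we obtain an invariant connection. It is rational on $B$ because $U_F$ fixes it. ∎

## 6. The surface is of log general type

**Proposition 6.1.** $\bar\kappa=2$.

*Proof.* If $\bar\kappa=1$, the ratios of forms of equal degree in $\bigcup R_F$ generate a field whose algebraic closure contradicts Proposition 5.2. So assume $\bar\kappa\le0$.

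**Step 1: every $X_F^\circ$ has first Betti number zero.** Consider all points of semiabelian $K$-varieties that are defined over $\tilde F$ and integral along $T$. By Weil's extension theorem, these are exactly the morphisms from the surfaces $X_F^\circ$ to semiabelian varieties. Their coordinates generate a $G$-stable field, which has transcendence degree $0$ or $2$ by Proposition 5.2.

Suppose the degree is $2$. Then some quasi-Albanese map $x:X_F^\circ\to A$ is generically finite, which forces $\bar\kappa=0$. When $\bar\kappa=0$, the quasi-Albanese map is dominant [Ka, Theorem 28]. Hence $A$ has dimension two, as does the quasi-Albanese variety $A'$ of $X_{F'}^\circ$ in (4). Both $x$ and $gx$ factor through $A'$, by isogenies followed by translations. This contradicts Lemma 2.1(c).

So all the quasi-Albanese varieties are trivial, which proves Step 1.

**Step 2: $\tilde F$ is a level.** Each compactification $X$ has irregularity zero and Kodaira dimension at most zero. So it is birational to $\mathbb P^2$, an Enriques surface or a K3 surface.

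Suppose some level is not rational. After at most an étale double cover it is birationally K3. All higher levels have positive geometric genus, so they are birationally K3 too. Their Galois groups act faithfully on the K3 lattice $\mathbb Z^{22}$, and hence have bounded order. Thus $\tilde F/F$ is finite.

Suppose all levels are rational. There is a constant $J$ such that every finite subgroup of the plane Cremona group has an abelian subgroup of index at most $J$ [Ser, Theorem 5.3]. (A similar use of this property appears in [GLM].) The finitely generated group $\pi_1(X^\circ)$ has finitely many subgroups of index at most $J$. If $F$ corresponds to their intersection, then $\tilde F/F$ is abelian. By Step 1 it is finite.

Take $F=\tilde F$, so that $G$ acts birationally on $X$. Choose $(X,\Delta)$ as in Lemma 3.1. For any birational morphism $\pi:X'\to X$ of smooth projective surfaces, Lemma 3.2(a) shows that $Q_{X'}-\pi^*Q_X$ is effective and exceptional. Hence $H^0(X,mQ_X)$ is $G$-stable, and by Lemma 2.1(b) it equals $K$.

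Let $L$ be an integral multiple of the nef part of the Zariski decomposition of $Q_X$. The nef part of $Q_{X'}$ is the pullback of that of $Q_X$. Therefore, whenever $\pi_1,\pi_2:X'\to X$ resolve an element of $G$,
$$\pi_1^*L=\pi_2^*L,\qquad\text{and}\qquad h^0(mL)=1\quad(m\ge1).\tag{7}$$

**Step 3: $L\ne0$.** Otherwise $|Q_X|$ is empty or negative definite. Contract it to a normal complete algebraic space [A, Corollary 6.12]. By normality, $D$ is regular on this space.

In characteristic zero, a regular derivation preserves the maximal ideal of an isolated singular point [Se2], and so lifts to its blow-up. It also lifts to normalisations [Se1]. These two operations resolve surface singularities, by Zariski's theorem. A smooth complete algebraic space of dimension two is projective. We thus obtain a smooth projective model on which $D$ is regular.

Let $g_{ij}$ be the transition functions of a very ample line bundle on this model. Since $H^1(\mathcal O)=0$, the cocycle $Dg_{ij}/g_{ij}$ is a coboundary. The bundle therefore has a connection over $D$, and its global sections contradict Lemma 2.1(a).

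**Step 4: conclusion.** By (7) and Riemann–Roch, $L^2=0$ and $K_X\cdot L\ge0$. Contract $(-1)$-curves orthogonal to $L$ until none remains. The divisor $L$ descends and (7) persists.

Now $K_X+3L$ is nef. By the cone theorem, it is enough to test curves $C$ with $-3\le K_X\cdot C<0$, and to show $L\cdot C\ge1$ for these. If $L\cdot C=0$, then $C^2\ge0$. The Hodge index theorem makes $C$ proportional to $L$, contradicting $K_X\cdot L\ge0$.

For $\pi_1,\pi_2$ as in (7), both expressions
$$K_{X'}+3\pi_1^*L=\pi_i^*(K_X+3L)+E_i\qquad(i=1,2)$$
are Zariski decompositions. Here $E_i$ is the relative canonical divisor, whose support is the exceptional locus of $\pi_i$. Thus $E_1=E_2$, and $G$ acts on $X$ by automorphisms.

Since $H^1(\mathcal O_X)=0$, the group $\operatorname{Pic}X$ is finitely generated. If $G$ had finite image in $\mathrm{GL}(\operatorname{Pic}X/\text{torsion})$, it would fix a very ample class, contrary to Lemma 2.1(b). Torsion subgroups of $\mathrm{GL}_n(\mathbb Z)$ are finite, so some $g\in G$ acts with infinite order. It fixes the nonzero isotropic class $L$, so its spectral radius is one.

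By Gizatullin's theorem, an automorphism of a projective surface whose action has infinite order and spectral radius one preserves a genus one fibration ([Gi], [DF, Theorem 4.3]). Let $C$ be a fibre. If $L\cdot C>0$, then $g$ fixes the class $L+C$ of positive square and acts with finite order. So $L\cdot C=0$, and a multiple of $L$ is linearly equivalent to a positive multiple of $C$. This contradicts (7). ∎

## 7. Log general type is impossible

We first prove an analogue of Cartan's uniqueness theorem. The volume form in the proof is a variant of those of Carlson–Griffiths and Sakai.

**Lemma 7.1.** *Let $\nu$ extend a component $P$ of $\Delta$. If $g\in G$ preserves $\nu$ and acts trivially on $\operatorname{gr}\Omega$, then $g\in U_F$.*

*Proof.* Let $\Phi$ be the volume form with logarithmic poles given by a smooth metric on $K_X+\Delta$. By compactness, there are finitely many rational functions $b_j$, chosen from local coordinate systems adapted to $\Delta$, such that
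$$\sum_{j<l}|d\log b_j\wedge d\log b_l|^2\ge c\,\Phi,\qquad c>0.$$
Let $Z$ be the reduced divisor of their zeros and poles, and put $M=\prod_j\max(|b_j|,|b_j|^{-1})$. Since $K_X+\Delta$ is big, the space $V=H^0(m(K_X+\Delta)-Z)$ defines a birational map for some $m$. Fix $0\neq\omega\in V$.

*We claim that all branches of all the forms $\gamma\omega$, for $\gamma\in G$, are locally uniformly bounded on $X_F^\circ$.*

Choose $\epsilon>0$ so small that $M^{6\epsilon}\|\omega\|^{2/m}$ extends continuously by zero over $Z$. Put
$$\psi=|\omega|^{2/m}\prod_j(1+|b_j|^{2\epsilon}).$$
This form is continuous on $X_F^\circ$ and smooth where it is positive. On that set,
$$i\partial\bar\partial\log\psi=\sum_j\frac{\epsilon^2|b_j|^{2\epsilon}}{(1+|b_j|^{2\epsilon})^2}\,i\,d\log b_j\wedge\overline{d\log b_j}\ \ge0,$$
and therefore
$$(i\partial\bar\partial\log\psi)^2\ge c'M^{-4\epsilon}\Phi\ge c''\psi.$$
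By the Ahlfors–Schwarz lemma for volume forms [Kob, §2.4], a form on a ball with these properties is at most a constant times the Poincaré volume. The constant depends only on $c''$.

By (4), a branch of $\gamma\omega$ on a coordinate ball is $\varphi^*\omega$, where $\varphi$ is a local biholomorphism into $X_F^\circ$ defined off a finite set. The plurisubharmonic function $\log\varphi^*\psi$ extends across this set, so $\varphi^*\psi$ is bounded near it. Take a nonzero polynomial $h$ that vanishes on the set and satisfies $|h|\le1$ on the ball. Apply the Ahlfors–Schwarz lemma to $|h|^{2\eta}\varphi^*\psi$ and let $\eta\to0$. Since $|\omega|^{2/m}\le\psi$, the claim follows.

Now choose coordinates $x,y$ at a general point of $P=\{x=0\}$. All the forms $g^n\omega$ have convergent Puiseux expansions
$$\sum_s c_{n,s}(y)\,x^s(dx\wedge dy)^m$$
on one fixed punctured bidisc. We choose the branches compatibly, so that $\nu$ is the order in $x$. By the claim and Cauchy's formula, $c_{n,s}(y)$ is bounded in $n$ for fixed $s$ and $y$.

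Since $g$ is trivial on $\operatorname{gr}\Omega$, it preserves the leading term of $d\log x\wedge d\log y$, and hence that of every pluricanonical form. Suppose $\xi=g\omega-\omega\ne0$. Then
$$g^n\omega-\omega=\sum_{i<n}g^i\xi$$
has leading term $n$ times that of $\xi$, contradicting boundedness. So $g$ fixes $V$ pointwise, and therefore fixes $F$. ∎

Let $Y=\operatorname{Proj}R_F$ be the log canonical model, with reduced boundary $\Delta_Y$, and put $Q=Q_Y$. We use the following standard facts ([KM, Chs. 3–4], [Ko, §§3.3, 4.1]).

* The pair $(Y,\Delta_Y)$ is log canonical, and $K_Y+\Delta_Y$ is ample.
* Along $\Delta_Y$, the surface has quotient singularities. So $rQ$ is Cartier for some $r\ge1$.
* On the normalisation $\bar P$ of a boundary component, $(K_Y+\Delta_Y)|_{\bar P}=K_{\bar P}+\mathrm{Diff}$. The different has coefficients $1-1/n$ with $1\le n\le\infty$, and it is compatible with finite crepant pullback.

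In particular, $(\bar P,\mathrm{Diff})$ is a hyperbolic orbifold.

We have $Q\ne0$. Otherwise $D$ is regular on $Y$ and preserves $\Delta_Y$. The Lie derivative then preserves each graded piece of $R_F$, contrary to Lemma 2.1(a).

**Lemma 7.2.** *Every component $P$ of $Q$ is transverse and satisfies $Q\cdot P=0$.*

*Proof.* For $g\in G$ and $F'=F\cdot gF$, the ring $R_{F'}$ is integral over both $R_F$ and $gR_F$. So $Y'=\operatorname{Proj}R_{F'}$ has two finite maps $f_1,f_2$ to $Y$, representing $g$, with
$$f_i^*(K_Y+\Delta_Y)=K_{Y'}+\Delta_{Y'},\qquad f_i^*Q=Q_{Y'}.\tag{8}$$

Let $\nu$ extend $P$, and let $G_\nu$ be its stabiliser. By (8), the orbit $G\nu$ lies above the finitely many components of $Q$. Hence $G$ is a finite union of sets $U_F\,g_i\,G_\nu$. Also by (8), $G_\nu$ acts on $(\bar P,\mathrm{Diff})$ by orbifold-étale correspondences.

Suppose $P$ is not transverse. Take $x\in K(P)\setminus K$. Then $y=\bar Dx$ is nonzero, and $\bar Dy=Ay^2$ for some $A\in K(P)$. Since $G_\nu$ commutes with $\bar D$, the chain rule gives (5). So $G_\nu$ preserves an affine connection on $\bar P$.

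Suppose instead that $P$ is transverse and $Q\cdot P\ne0$. Then $\theta^r$ is a $G_\nu$-invariant rational section of $\mathcal O(rQ)|_{\bar P}$. Its divisor is nonzero, and it is invariant by (8).

In either case, Lemma 5.1 gives a $G_\nu$-invariant $x\in K(P)\setminus K$. There is also an invariant homogeneous element of nonzero degree, namely $\bar Dx$ or $\theta$. All of $\operatorname{gr}\Omega$ is algebraic over the field these two elements generate over $K$. So a finite-index subgroup $H\subseteq G_\nu$ fixes $\operatorname{gr}F$.

Every graded automorphism of $\operatorname{gr}\Omega$ over $\operatorname{gr}F$ comes from $U_F\cap G_\nu$: let it act termwise on Puiseux series. Thus each element of $H$ is the product of an element of $U_F$ and an element acting trivially on $\operatorname{gr}\Omega$. By Lemma 7.1, $H\subseteq U_F$. So $G$ is a finite union of double cosets of $U_F$, and has finite orbits. This contradicts (2). ∎

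**The final contradiction.** We construct the formal function measuring the time a solution takes to reach $Q$.

For $s\in\mathbb Q$, put $\mathcal F_s=\mathcal O_Y(\lfloor sQ\rfloor)$ and $\mathcal G_s=\mathcal F_s/\mathcal F_{s-\epsilon}$, with $\epsilon>0$ small. The sheaves $\mathcal G_s$ are supported on $|Q|$ and have no nonzero sections supported at points. They vanish outside a discrete set of values of $s$.

We have $D\mathcal F_s\subseteq\mathcal F_{s+1}$. By Lemma 7.2 and (3), the induced map $\mathcal G_s\to\mathcal G_{s+1}$ is multiplication by $-s\theta$ at each generic point. For $s<0$ it is therefore $\mathcal O_Y$-linear and injective, with cokernel of finite length.

Since $Q$ has degree zero on each of its components,
$$\chi(\mathcal G_{s-r})=\chi\big(\mathcal G_s\otimes\mathcal O(-rQ)\big)=\chi(\mathcal G_s).$$
So all these injections are isomorphisms. Consequently, for every $n\geq 1$,
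$$D:\mathcal F_{-1}/\mathcal F_{-n-1}\longrightarrow\mathcal F_0/\mathcal F_{-n}$$
is an isomorphism of sheaves of abelian groups.

The preimages of $1$ define a section $\tau$ of $\mathcal F_{-1}$ on the formal completion along $|Q|$. Its power $\tau^r$ is a section of the line bundle $\mathcal O(-rQ)$. On each component of $Q$, this bundle has degree zero and the section is nonzero. So $\tau^r$ vanishes nowhere.

The principal parts of $\tau^{-r},\dots,\tau^{-nr}$ are then $n$ linearly independent global sections of $\mathcal O(nrQ)/\mathcal O$. If $n>h^1(Y,\mathcal O_Y)$, some nonzero linear combination lifts to a rational function $f\notin K$ with poles only on $|Q|$. The function $Df$ also has poles only on $|Q|$, and $f,Df$ are algebraically independent by (2). Hence $Q$ is big.

But Lemma 7.2 says that $Q$ is nef with $Q^2=0$. This contradiction proves that $Gu$ is finite.

## 8. Proofs of Theorem A and Corollary B

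We have shown that interalgebraicity over $k$ has finite classes on the realisations of $p$. By elimination of imaginaries, the class of $u$ is coded by a tuple $\pi(u)$ from $k\langle u\rangle$. Realisations with distinct codes are pairwise independent, and so are independent by triviality. Realisations with the same code are dependent. This proves Theorem A. ∎

Let $\mathcal Y$ be trivial and strongly minimal of order two over $k$, and let $k'$ be a finitely generated differential extension. Finite tuples have finite weight, so $k'^{\rm alg}$ contains no infinite independent set of generic points of $\mathcal Y$. By Theorem A, it contains only finitely many generic points. This proves the first assertion of Corollary B.

If $\mathcal Y$ is strongly minimal of order two over the constants, it is trivial [CFN, Proposition 5.8]. Its algebraic points are constant. Its constant points form a definable subset omitting the generic type, so there are finitely many. ∎

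## 9. Proof of Theorem C

### Picard's uniformisation

We recall classical results of Picard; see [DM] and [Sh]. The periods of $dx/w$ on the curves
$$w^3=x(x-1)(x-t)(x-y)$$
span the three-dimensional solution space of Appell's system $F_1(\frac13,\frac13,\frac13,1)$. This system consists of
$$3(t-y)v_{ty}=v_t-v_y,$$
$$t(1-t)v_{tt}+y(1-t)v_{ty}+(1-\tfrac53t)v_t-\tfrac13yv_y-\tfrac19v=0,$$
and the last equation with $t$ and $y$ exchanged.

Where $ty(t-1)(y-1)(t-y)\ne0$, the projective period map is a local biholomorphism to a ball $\mathbb B\subset\mathbb P^2$. Its inverse identifies $S=\Gamma\backslash\mathbb B$ with the projective $(t,y)$-plane minus four points. These are $(0,0)$, $(1,1)$ and the points at infinity of the two axes. Here $\Gamma$ is a congruence subgroup of $\mathrm{PU}(2,1;\mathbb Z[e^{2\pi i/3}])$.

Lines in $\mathbb B$ correspond to zero curves of solutions $v$. Along such a curve $y=y(t)$, we have
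$$v=0,\qquad v_t=-y'v_y,\qquad v_{tt}+2y'v_{ty}+y'^2v_{yy}+y''v_y=0.$$
Eliminating the second derivatives by Appell's system gives (1). There is a line through every point in every direction. So the local solutions of (1) are exactly the images of the lines along which $t$ is a coordinate.

For each positive vector defined over $\mathbb Q(e^{2\pi i/3})$, the orthogonal line meets $\mathbb B$ in a disc whose image in $S$ is a Shimura curve. These lines are dense among all lines meeting $\mathbb B$. Hence (1) has infinitely many solutions in $\mathbb C(t)^{\rm alg}$.

### Independence

**Lemma 9.1.** *If $\gamma\in\mathrm{PU}(2,1)$ commensurates $\Gamma$ and $t\circ\gamma=t$, then $y\circ\gamma=y$.*

*Proof.* The algebraic function $\phi(t,y)=y\circ\gamma$ carries solutions of (1) to solutions, because $\gamma$ preserves lines. The transformation rule (6) for the cubic term shows that, for fixed $t$, it preserves
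$$\frac{dy^2}{y(y-1)(y-t)}.$$
Fix a general $t$, and uniformise the Legendre curve by an even elliptic function $y=\wp(z)$ with a double pole at $0$. Then $\phi=\wp(z+c)$ for some $c$.

The correspondence defined by $\gamma$ is proper over both copies of $S$. The only point of the projective line $t=\text{const}$ missing from $S$ is $y=\infty$. So $\phi\to\infty$ as $z\to0$. Thus $c$ is a period, and $\phi=y$. ∎

We use the Ax–Schanuel theorem with derivatives of Mok, Pila and Tsimerman [MPT, Theorem 1.3], in the following case.

> Suppose an irreducible analytic curve in $\mathbb B^m$ lies in no proper weakly special subvariety. Restrict to it the affine coordinates of the factors, the functions $t,y$ on each factor, and their partial derivatives of order at most two. The field they generate has transcendence degree at least $8m+1$ over $\mathbb C$.

The idea of deducing strong minimality from such a theorem comes from [FS].

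Weakly special subvarieties are orbits of semisimple $\mathbb Q$-subgroups. Since $\mathrm{PU}(2,1)$ is simple, Goursat's lemma shows that on a proper one at least one of the following holds:

1. Some coordinate $z_i\in\mathbb B$ is constant.
2. Some $z_i$ lies over one of countably many algebraic curves in $S$.
3. We have $z_i=\gamma z_j$ for some $i\ne j$, with $\gamma$ in the countable commensurator of $\Gamma$.

Let $y_1,\dots,y_m$ be distinct solutions of (1) outside $\mathbb C(t)^{\rm alg}$, in any differential extension of $\mathbb C(t)$. Let $W$ be the locus over $\mathbb C$ of $(t,y_1,y_1',\dots,y_m,y_m')$. It is invariant under the vector field defined by (1).

The image of $W$ in $S^m$ dominates each factor, so it lies in no subvariety of kind 2. If it lay in one of kind 3, it would dominate that correspondence. We would then have $t\circ\gamma=t$, and Lemma 9.1 would give $y_i=y_j$. The trajectory through a very general point of $W$ therefore lifts to a curve in $\mathbb B^m$ satisfying neither 2 nor 3. It does not satisfy 1, because $t$ varies. So the theorem applies to this curve.

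On each factor choose a basis of periods $v_0,v_1,v_2$ such that $v_1/v_0$ and $v_2/v_0$ are affine coordinates and the trajectory lies on $v_2=0$. By Appell's system and inversion of jets, the functions in the theorem are rational in $t$, $y_i$ and the ratios to $v_0$ of the nine quantities $v_j,\partial_tv_j,\partial_yv_j$. One of these ratios is $1$. Along the trajectory, the other eight satisfy
$$v_2=0,\qquad\partial_tv_2=-y_i'\,\partial_yv_2.$$
Each factor thus adds at most six to the transcendence degree over $\mathbb C(t,y_i,y_i')$. We obtain
$$8m+1\le\dim W+6m.$$
So $\dim W=2m+1$, and the solutions are independent and of order two.

### Strong minimality

Let $k\supseteq\mathbb C(t)$ be an algebraically closed differential field, and let $y\notin k$ be a solution. A Morley sequence of $\operatorname{tp}(y/k)$ consists of distinct nonalgebraic solutions, so it is independent over $\mathbb C(t)$. The type therefore does not fork over $\mathbb C(t)$, and has order two. Equation (1) has only one such type over $k$. Hence its solution set is strongly minimal, and it is geometrically trivial by the independence just proved.

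A trivial minimal type is orthogonal to the constants. So every solution algebraic over $\mathbb C(t)$ is algebraic over $\mathbb Q(t)$. There are infinitely many of these, and the set is not ω-categorical. ∎
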